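\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathfrak h}
\newcommand{\ii}{\mathrm i}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Precise lower tail large deviations of the stochastic six-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

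\begin{document}

\begin{abstract}
Das, Liao and Mucciconi proved that the lower tail of the stochastic six-vertex model with step initial condition obeys a large deviation principle at speed $N^2$, with a rate function in variational form. We find the asymptotics of the probability itself. It equals $\mathsf C N^{-1/12}e^{-N^2\Phi}(1+O(N^{-2}))$, where both $\Phi$ and $\mathsf C$ are expressed through theta functions, and the correction expands to all orders in $N^{-2}$. At fixed asymmetry the result is uniform in the remaining parameters. It covers all deviations from size $N^{1/2+\e}$ up to the largest possible one, and the whole distribution in the frozen region.

The proof writes a $q$-binomial moment of the height function as the partition function of a log-gas with two species. We analyse this gas by a maximum principle and discrete loop equations. MacMahon's formula fixes the constant.
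\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The model and main results}
Let $a,q\in(0,1)$ and put $b=(1-a)/(1-aq)$. The stochastic six-vertex model (S6V) of Gwa and Spohn \cite{GS92} is a random family of up-right paths in $\mathbb Z_{\ge1}^2$ that share no edges. Under the step initial condition, one path enters each row from the left and none enters from below. A path that reaches a vertex alone goes straight with probability $b$ if it is moving horizontally, and with probability $qb$ if it is moving vertically. Otherwise it turns. Two paths that meet use both outgoing edges.

Let $\h_{M,N}$ be the number of paths that leave $[1,M]\times[1,N]$ through its right side. This is $\h(M+1,N)$ in the notation of \cite{DLM24}. By \cite{BCG16}, if $M/N\to\kappa$ then $\h_{M,N}/N$ converges in probability to
\[
\gamma_\kappa=\frac{(1-\sqrt{a\kappa})^2}{1-a}\quad\text{for }a<\kappa<1/a,\qquad \gamma_\kappa=(1-\kappa)_+\quad\text{otherwise}.
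\]
The two cases are called the liquid and the frozen region. In the liquid region $-\h_{M,N}$ has Tracy--Widom fluctuations, so large values of $\h_{M,N}$ form the \emph{lower} tail. Das, Liao and Mucciconi \cite[Theorem 1.2]{DLM24} proved that
\begin{equation}\label{DLM}
\Pr\big(\h_{\lfloor\kappa N\rfloor,N}\ge sN\big)=\exp\big(-N^2\Phi^{(-)}_\kappa(s)+o(N^2)\big),\qquad s\in[\gamma_\kappa,1].
\end{equation}
Their rate function is an infimal deconvolution of a minimal energy, and they left its explicit form open.

We compute $\Phi_\kappa^{(-)}$, and we determine the term $o(N^2)$ up to any negative power of $N$. The answer involves four functions $\cI,\Pi,\Xi,p$ on
\[
\cD=\{(a,M,N,r)\in(0,1)\times(0,\infty)^3:\ N\gamma_{M/N}<r<N\}.
\]
They are defined in Section \ref{s.rate}, and are homogeneous in $(M,N,r)$ of degrees $2,1,1,0$. We write $(x;p)_\infty=\prod_{j\ge0}(1-xp^j)$, and $\zeta$ is the Riemann zeta function.

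\begin{theorem}\label{t.main}
Fix $a,q\in(0,1)$, $\e>0$ and $n\ge1$. Let $M,N,r$ be positive integers such that $\kappa=M/N\in[\e,1/\e]$ and $s=r/N\in[\gamma_\kappa+\e,1-\e]$. Then, uniformly as $N\to\infty$,
\[
\Pr(\h_{M,N}\ge r)=\mathsf C_\kappa(s)\,N^{-1/12}\,e^{-N^2\Phi_\kappa(s)}\Big(1+\sum_{h=1}^{n-1}\frac{\mathsf c_h(\kappa,s)}{N^{2h}}+O(N^{-2n})\Big),
\]
where the $\mathsf c_h$ are bounded and, with all functions evaluated at $(a,\kappa,1,s)$,
\[
\Phi_\kappa(s)=\cI,\qquad \mathsf C_\kappa(s)=\frac{e^{\zeta'(-1)}}{(p;p)_\infty}\,\Xi^{-1/12}.
\]
The same expansion holds for $\Pr(\h_{M,N}=r)$. In particular $\Phi_\kappa^{(-)}=\Phi_\kappa$ on $(\gamma_\kappa,1)$.
\end{theorem}

This is a special case of a result in which $a$, $\kappa$ and $s$ may all degenerate. The large parameter is then the slope $\Pi=\partial_r\cI$. Throughout the paper
\[
k=N-r,\qquad r'=M-k .
\]
Let $\mathsf s(n)=(2\pi)^{-n/2}n^{1/12-n^2/2}e^{3n^2/4-\zeta'(-1)}\prod_{j<n}j!$. By the Stirling series of the Barnes function, $\log\mathsf s(n)$ has an asymptotic expansion in $n^{-2},n^{-4},\dots$. Put
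\begin{equation}\label{defS}
\mathsf S=\frac{\mathsf s(k)\,\mathsf s(r)\,\mathsf s(r')\,\mathsf s(k+r+r')}{\mathsf s(M)\,\mathsf s(N)\,\mathsf s(r+r')},\qquad
\mathsf L=\log\Big(2+\frac{M+N}{\Pi}\Big),\qquad \cN=M+N+\frac1{1-a}.
\end{equation}

\begin{theorem}\label{t.unif}
Fix $q\in(0,1)$. There are functions $F_2,F_3,\dots$ on $\cD$, with $F_h$ homogeneous of degree $2-2h$ and $|F_h|\le C(q,h)\,\mathsf L\,\Pi^{2-2h}$, such that the following holds. Fix $\e>0$ and $n\ge 1$. Let $(a,M,N,r)\in\cD$, with $M,N,r$ integers and $\Pi\ge\cN^\e$. If $\cN$ is large enough, then $\Pr(\h_{M,N}\ge r)$ and $\Pr(\h_{M,N}=r)$ are both equal to
\begin{equation}\label{e.unif}
\mathsf S\,\frac{e^{\zeta'(-1)}}{(p;p)_\infty}\,\Xi^{-1/12}\exp\Big(-\cI+\sum_{h=2}^nF_h+O\big(\mathsf L\,\Pi^{-2n}\big)\Big).
\end{equation}
The threshold for $\cN$ and the implied constant depend only on $q,\e,n$.
\end{theorem}

\begin{corollary}\label{c.range}
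Fix $a,q$ and $\e>0$, and let $\kappa=M/N$ range over a compact subset of $(0,\infty)$. For large $N$, \eqref{e.unif} holds uniformly for $\gamma_\kappa N+N^{1/2+\e}\le r<N$. If the compact set is disjoint from $[a,1/a]$, it holds uniformly for all $\gamma_\kappa N<r<N$.
\end{corollary}

At $r=N$ the probability is exactly $b^{MN}$. Our results do not cover deviations smaller than $N^{1/2+\e}$ in the liquid region, because the proof needs a gap between two groups of particles that is wide compared with the lattice spacing.

Three earlier papers besides \cite{DLM24} are close to this one. Byun, Charlier, Moreillon and Simm \cite{BCMS25} obtained large deviations up to the constant term for geometric last passage percolation, which is the determinantal case $q=0$. For $M=N$, setting $q=0$ in our constant gives the one in their Theorem 1.1. Cafasso, Mucciconi and Ruzza \cite{CMR26} treated the $q$-deformed polynuclear growth, a Poissonian limit of the S6V. They expressed its rate function through elliptic functions. By Riemann--Hilbert methods they also expanded the tail of a randomly shifted height function, up to a constant that they did not determine. For the S6V itself, Ghosal and Silva \cite{GS25} found the leading order of the logarithm of the tail for deviations between the orders $N^{1/3}$ and $N^{1/2-\e}$. Earlier bounds on these scales are in \cite{DHS24}.

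\subsubsection{Description of the rate function and the constant}\label{s.rate}
For $x,y,z\in(0,1)$ and $c>0$ put $p=qxyz$, and consider the system
\begin{equation}\label{sys}
\begin{aligned}
\log\frac1a&=\sum_{j\ge1}\frac{(1-q^j)(1-z^j)(x^j+y^j)}{j(1-p^j)},&
r&=c\sum_{j\ge1}\frac{(1-q^j)(1-z^j)(x^j+y^jp^j)}{(1-p^j)^2},\\
N&=c\sum_{j\ge1}\frac{(1-q^j)(x^j+y^jz^j)}{1-p^j},&
M&=c\sum_{j\ge1}\frac{(1-q^j)(y^j+x^jz^j)}{1-p^j}.
\end{aligned}
\end{equation}
With the theta function $\Theta(\omega)=(\omega;p)_\infty(p/\omega;p)_\infty/(p;p)_\infty^2$, define
\begin{align}
\cI&=\frac{N^2}2\log\frac{N\Theta(x)\Theta(qx)}{c\,\Theta(q)}+\frac{M^2}2\log\frac{M\Theta(y)\Theta(qy)}{c\,\Theta(q)}-MN\log\frac{(1-a)\Theta(qx)\Theta(qy)}{\Theta(q)\Theta(z)}\notag\\
&\qquad-\tfrac12\big(r^2\log x+r'^2\log y+k^2\log z\big),\label{defI}\\
\Pi&=k\log z-r\log x-r'\log y,\label{defPi}\\
\Xi&=c\sqrt{xyz}\;\Theta(q)\Theta(z)\left|\frac{\omega\,\Theta(z/\omega^2)}{\Theta(\omega)^2\,\Theta(z/\omega)^2}\right|.\label{defXi}
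\end{align}
Here $\omega\ne0$ is any critical point of $\omega\mapsto\Theta(x\omega)/\Theta(qx\omega)$; the choice does not matter. Exchanging $x$ and $y$ exchanges $M$ with $N$ and $r$ with $r'$. It replaces $\omega$ by $z/\omega$ and leaves $a,k,\cI,\Pi,\Xi$ unchanged.

\begin{theorem}\label{t.rate}
For each point of $\cD$ the system \eqref{sys} has exactly one solution $(x,y,z,c)$, and this solution is real analytic on $\cD$. Moreover $\partial_r\cI=\Pi>0$ and $\partial_r^2\cI=-\log(xyz)>0$. Hence $\Phi_\kappa$ is real analytic, strictly increasing and strictly convex on $(\gamma_\kappa,1)$.
\end{theorem}

\subsection{Proof ideas}
As in \cite{DLM24}, we start from an identity of Borodin and Olshanski \cite{Bor18,BO17} for the $q$-Laplace transform of the height function. We extract a single Taylor coefficient from it, which gives the $q$-binomial moment $\cB_r=\Ex\binom{\h}{r}_q$. In the lower tail $\cB_r$ is very close to $\Pr(\h=r)$, so we need neither a deconvolution nor \eqref{DLM}. Also, $\cB_r$ is proportional to the partition function of a discrete log-gas with $r$ particles of one type and $k$ of another. The equilibrium measure has two bands, and we construct it on an elliptic curve. Similar parametrizations appear in \cite{ZJ00,CMR26}.

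To control the gas, we note that with overwhelming probability no rearrangement of three sites increases the weight by much. A maximum principle turns this into a polylogarithmic bound on the fluctuation of the logarithmic potential. The bound holds on all scales at once, which is what makes Theorem \ref{t.unif} uniform. For a related use of the maximum principle for Coulomb gases, see \cite{Tho25}.

We then expand $\partial_a\log\cB_r$ with Nekrasov's equations, which were brought to discrete ensembles by Borodin, Gorin and Guionnet \cite{BGG17}. Expansions with fixed filling fractions are developed in \cite{BG13,BGG26}. We give a direct argument because our two bands may have very different sizes. The first two coefficients are integrated in closed form, the second by variational formulas of the kind used for matrix models in \cite{Ake96,EKK04}. Finally we integrate from $a=1$, where $b^{-rr'}\cB_r$ becomes the number of plane partitions in an $r\times r'\times k$ box.

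\subsection*{Outline} Section \ref{s.eq} introduces the gas and its equilibrium measure, and proves Theorem \ref{t.rate}. Section \ref{s.exp} contains the expansion. Section \ref{s.main} proves the remaining results. Estimates and identities for elliptic functions are in Appendices \ref{a.scale} and \ref{a.ell}.

\subsection*{Notation and conventions} We fix $q$ and write $\eta=\log(1/q)$, $t=\log(1/a)$, $\nu=M-N$, $a_1=aq$ and $a_2=a$. The constants $C$, and those implicit in $O$, $\lesssim$ and $\asymp$, may depend on $q$ and on fixed auxiliary parameters such as $\e,n,h$. Unless we say otherwise, they do not depend on $a,M,N,r$. The symbol $\oint$ includes the factor $1/(2\pi\ii)$.

\section{A log-gas with two species and its equilibrium measure}\label{s.eq}

In this section we express $\cB_r$ as a partition function, and construct the measure around which the corresponding gas concentrates.

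\subsection{The $q$-binomial moments}
\begin{proposition}[{\cite[Proposition 8.4]{BO17}; see also \cite[Proposition 3.1]{DLM24}}]\label{p.BO}
Let the partition $\lambda$ have law $(1-a)^{MN}a^{|\lambda|}s_\lambda(1^M)s_\lambda(1^N)$, and put $\ell_i=\lambda_i+N-i$. Then for $T>0$,
\[
\Ex\prod_{i=0}^{\h_{M,N}-1}(1+Tq^i)=\Ex\prod_{i=1}^N(1+Tq^{\ell_i}).
\]
\end{proposition}

If $M<N$, the $\ell_i$ include $0,\dots,N-M-1$, and the identity shows that $N-\h_{M,N}$ and $M-\h_{N,M}$ have the same law. The set $\cD$ and our formulas have the same symmetry. So \emph{we assume $M\ge N$ from now on}. In \eqref{sys} this is equivalent to $x\le y$.

A \emph{configuration} consists of $r$ particles of type 1 and $k$ particles of type 2 on distinct sites of $\mathbb Z_{\ge0}$. Its weight is
\begin{equation}\label{weight}
\prod_{i<j}(\ell_i-\ell_j)^2\prod_{i=1}^N\frac{(\ell_i+\nu)!}{\ell_i!}\,a_{\mathrm{type}(i)}^{\ell_i}.
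\end{equation}
Let $Z_{r,k}$ be the total weight, and let $\mathbf P,\mathbf E$ refer to the normalized measure. Compare the coefficients of $T^r$ in Proposition \ref{p.BO}, using the $q$-binomial theorem and Weyl's dimension formula. This gives
\begin{equation}\label{Br}
\cB_r:=\Ex\binom{\h_{M,N}}{r}_q=q^{-\binom r2}\frac{Z_{r,k}}{Z_{0,N}},\qquad Z_{0,N}=\frac{a^{\binom N2}}{(1-a)^{MN}}\prod_{j=0}^{N-1}j!\,(j+\nu)!.
\end{equation}

\subsection{The equilibrium measure}
Fix $(x,y,z,c)$ and define real numbers $a,M,N,r$ by \eqref{sys}. Put
\[
x=e^{-A},\quad y=e^{-B},\quad z=e^{-w},\quad L=A+B+w+\eta,\quad \alpha=w/2,\quad\beta=\alpha+A,\quad\beta'=\beta+\eta .
\]
The function $\theta(u)=e^{u/2}\Theta(e^{-u})$ is odd and entire. It satisfies $\theta'(0)=1$, $\theta(u+2\pi\ii)=-\theta(u)$ and $\theta(u+L)=-e^{u+L/2}\theta(u)$. Let $\psi=\theta'/\theta$ and $P=-\psi'$. Then $\psi(u+L)=\psi(u)+1$, and
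\begin{equation}\label{fourier}
\psi(u)=\frac12+\sum_{j\ne0}\frac{e^{-ju}}{1-p^j}\quad(0<\Re u<L),\qquad P(u)=\sum_{n\in\mathbb Z}\frac1{4\sinh^2((u+nL)/2)}.
\end{equation}
Elliptic functions below have periods $L$ and $2\pi\ii$. The \emph{mean} of a function is its average over a vertical period. Define
\[
X(u)=c\,\psi(\alpha-u)+c\,\psi(\alpha+u)+c_0,\qquad Y(u)=\frac{\theta(A+\eta)}{\theta(A)}\,\frac{\theta(\beta-u)}{\theta(\beta'-u)},
\]
where $c_0$ is chosen so that $X(\beta)=0$. Let $g=Y'/Y=\psi(u-\beta)-\psi(u-\beta')$. Both $X$ and $g$ are elliptic, and $Y(u+L)=Y(u)/q$. From \eqref{sys} and \eqref{fourier},
\begin{equation}\label{values}
Y(\alpha)=1,\quad Y(-\alpha)=1/a,\quad g(\alpha)=-N/c,\quad g(-\alpha)=-M/c,\quad X(\beta')=-\nu .
\end{equation}
Multiplying Fourier series shows that the mean of $-Xg$ on the imaginary axis is
\begin{equation}\label{kseries}
c\sum_{j\ge1}\frac{(1-q^j)(x^j+y^j)(z^j-p^j)}{(1-p^j)^2}=N-r=k .
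\end{equation}
Comparing poles, zeros and means, we obtain
\begin{gather}
X(u)g(u)=N\psi(u-\alpha)-M\psi(u+\alpha)+\nu\psi(u-\beta')+r',\label{Xg}\\
Y(u)Y(-u)=\frac{X(u)}{a(X(u)+\nu)},\label{YY}\\
X(u)-X(v)=\frac{c\,\theta(2\alpha)\,\theta(u-v)\,\theta(u+v)}{\theta(\alpha-u)\theta(\alpha+u)\theta(\alpha-v)\theta(\alpha+v)}.\label{XX}
\end{gather}

The map $X$ sends the rectangle $0<\Re u<L/2$, $0<\Im u<\pi$ conformally onto the upper half-plane. The corners $L/2$, $L/2+\ii\pi$, $\ii\pi$, $0$ go to points $e_1<e_2<e_3<e_4$. Since $\alpha<\beta<L-\alpha$, we have $e_1\ge X(\beta)=0$. We call $J_1=[e_1,e_2]$ and $J_2=[e_3,e_4]$ the \emph{bands}. Thus $X$ maps the cylinder $0<\Re u<L/2$ onto the complement of the bands in the sphere. Put
\[
\sigma_j(\xi)=\sqrt{(\xi-e_{2j-1})(\xi-e_{2j})},\qquad\sigma=\sigma_1\sigma_2,
\]
with $\sigma_j(\xi)\sim\xi$ at infinity.

By the product formula for $\Theta$, for $0<\Im u<\pi$ the number $-\arg Y(u)$ is the sum of the angles under which the disjoint intervals $[e^{\beta+nL},e^{\beta'+nL}]$ are seen from $e^u$. It therefore lies in $(0,\pi)$. In particular $g$ has no zeros on the lines $\Im u=0$ and $\Im u=\pi$. Its two zeros $u_\pm$ are thus complex conjugate modulo periods. With $\omega=e^{u_\pm-\alpha}$, formula \eqref{XX} turns \eqref{defXi} into
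\begin{equation}\label{Xi2}
\Xi=\sqrt p\,\theta(\eta)\,|X'(u_\pm)| .
\end{equation}

As a function of $\xi=X(u)$ in the upper half-plane, $G=\log Y$ has imaginary part in $(-\pi,0)$, and $G\sim N/\xi$ at infinity. Hence
\[
G(\xi)=\int\frac{d\mu(\lambda)}{\xi-\lambda}
\]
for a measure $\mu$ of mass $N$ with density $\rho=-\pi^{-1}\arg Y\le1$. Since $x\le y$, we have $\beta'>L/2$, so $Y$ has no pole on the closed cylinder. Inside the bands $0<\rho<1$. If $\beta<L/2$ then $\rho=1$ on $(0,e_1)$, and we call $[0,e_1)$ the \emph{saturated interval}. Otherwise the saturated interval is empty. Everywhere else $\rho=0$. Let $\mu_1$ and $\mu_2$ be the restrictions of $\mu$ to $[0,e_2]$ and $J_2$. The mass of $\mu_2$ is the integral $\oint G\,d\xi$ around $J_2$, which equals $k$ by \eqref{kseries} and integration by parts. So $\mu_1$ has mass $r$.

For $j=1,2$ put
\[
R_j=\xi e^{-G}+a_j(\xi+\nu)e^G,\qquad Q_j=\xi e^{-G}-a_j(\xi+\nu)e^G,\qquad H_j=Q_j/\sigma_j .
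\]
For $\xi\ge0$ define the effective potentials
\[
U_j(\xi)=\xi\log(\xi/a_j)-(\xi+\nu)\log(\xi+\nu)-2\int\log|\xi-\lambda|\,d\mu(\lambda)+\text{const},
\]
normalized by $U_j(e_{2j})=0$.

\begin{proposition}\label{p.eq}
The functions $R_j$ and $H_j$ are holomorphic in $\mathbb C\setminus J_{3-j}$, and for some $h_1,h_2\ge0$,
\begin{equation}\label{herg}
H_1(\xi)=1-a_1+\int_{J_2}\frac{h_1(\lambda)\,d\lambda}{\lambda-\xi},\qquad H_2(\xi)=1-a_2+\int_{J_1}\frac{h_2(\lambda)\,d\lambda}{\xi-\lambda}.
\end{equation}
We have $U_j=0$ on $J_j$. Outside the saturated interval, $U_j$ increases as one moves away from $J_j$. On the saturated interval $U_1$ is negative and increasing. Finally $U_2-U_1\ge U_2(e_2)>0$ on $[0,e_2]$, and $U_1>U_2$ on $J_2$.
\end{proposition}

\begin{proof}
The only possible zero of $e^G$ off the bands is a simple zero at $0$. So $R_j,Q_j$ are holomorphic off the bands. Let $u^*=L-u$ if $j=1$, and $u^*=-u$ if $j=2$. By \eqref{YY},
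\begin{equation}\label{RQ}
R_j=a_j(X+\nu)\big(Y(u^*)+Y(u)\big),\qquad Q_j=a_j(X+\nu)\big(Y(u^*)-Y(u)\big).
\end{equation}
These are even and odd under $u\mapsto u^*$, so $R_j$ and $H_j$ extend across $J_j$. They are bounded near the other band. On the upper side of either band $\Im Q_j>0$, because $\Im Y<0$ there. Cauchy's formula gives \eqref{herg}.

Next, $U_j'=\log|Y(u^*)/Y(u)|$, which vanishes on $J_j$. Off the bands,
\begin{equation}\label{tanh}
\tanh(U_j'/2)=Q_j/R_j ,
\end{equation}
and $R_j$ is negative inside the saturated interval and positive elsewhere. By \eqref{herg}, $Q_1$ has the sign of $\sigma_1$ to the left of $e_3$, and $Q_2$ has the sign of $\sigma_2$ to the right of $e_2$. Together with $U_1'=U_2'+\eta$, this gives the remaining claims.
\end{proof}

The geometry of $\mu$ is governed by
\[
\Lambda=cy(1-z),\qquad d(\xi)=\Lambda+|\xi-e_2|,\qquad d_3=d(e_3),\quad d_4=d(e_4).
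\]
Let $\cO_j^\e$ be the union of the open discs with centre $\lambda\in J_j$ and radius $\e d(\lambda)$. It is convex, because $d$ is affine on $J_j$. Write $\Gamma_j^\e=\partial\cO^\e_j$, $\cO^\e=\cO_1^\e\cup\cO_2^\e$ and $\Gamma^\e=\Gamma_1^\e\cup\Gamma_2^\e$. Near $J_j$ put $\cK=R_j/Q_j$. The next lemma is proved in Appendix \ref{a.scale}.

\begin{lemma}\label{l.scale}
\begin{enumerate}
\item[(a)] We have $e_2-e_1\lesssim\Lambda$ and $0<e_2-r\lesssim\Lambda\lesssim e_2$. Also $e_3-e_2\asymp d_3\asymp\Lambda/y$ and $d_4\asymp c/(1-z)$. In particular $d_3d_4\asymp c^2$.
\item[(b)] We have $\Lambda\lesssim\Pi\lesssim(1+B)\Lambda$.
\item[(c)] There is $\e_0=\e_0(q)>0$ such that $\cO_1^{\e_0}$ and $\cO_2^{\e_0}$ lie on opposite sides of the vertical strip over the middle third of $[e_2,e_3]$, and such that for each $\e<\e_0$,
\[
|\cK|\lesssim1\ \text{ on }\cO_1^{\e_0}\setminus\cO_1^\e,\qquad 1+|\cK|\lesssim\sqrt{d_3d}/\Lambda\ \text{ on }\cO_2^{\e_0}\setminus\cO_2^\e.
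\]
In both cases $|\cK|\lesssim d/\Lambda$.
\end{enumerate}
\end{lemma}

\subsection{Dependence on the parameters}
The following lemma is proved in Appendix \ref{a.ell}.

\begin{lemma}\label{l.var}
The map $(x,y,z,c)\mapsto(a,M,N,r)$ has invertible differential everywhere. At fixed $M$ and $N$,
\[
\partial_r\Pi=A+B+w,\qquad\partial_t\Pi=-c,\qquad\partial_r\cI=\Pi,\qquad-\partial_t\cI=f_0:=\frac{N^2}2+\frac{aMN}{1-a}-\int\lambda\,d\mu(\lambda).
\]
\end{lemma}

The factors $(1-q^j)/(1-p^j)$ and $(1-q^j)/(1-p^j)^2$ in \eqref{sys} and \eqref{kseries} are bounded above and below. Therefore
\begin{equation}\label{sizes}
t\asymp\log\frac{1-yz}{1-y},\quad M\asymp\frac{cy}{1-y},\quad r'\asymp\frac{\Lambda}{(1-y)(1-yz)},\quad r\lesssim\frac{cx}{1-x},\quad k\lesssim\frac{cyz}{1-yz}.
\end{equation}
In particular
\begin{equation}\label{sizes2}
1-a\gtrsim\frac{y(1-z)}{1-yz}\ge\frac\Lambda c,\qquad y\gtrsim\min(t,1),\qquad\frac1{(1-y)(1-z)}\asymp\frac M\Lambda .
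\end{equation}

\begin{proof}[Proof of Theorem \ref{t.rate}]
\emph{Uniqueness.} Let $\mu,\tilde\mu$ come from two solutions, and put $U=\min(U_1,U_2)$. Since $\tilde\rho\le1$, Proposition \ref{p.eq} gives
\[
\sum_j\int U_j\,d\tilde\mu_j\ge\int U\,d\tilde\mu\ge\int U\,d\mu=\sum_j\int U_j\,d\mu_j .
\]
Add the same inequality with the two solutions exchanged. It follows that the logarithmic energy of $\tilde\mu-\mu$, a signed measure of mass zero, is nonpositive. Hence $\tilde\mu=\mu$. The bands determine $L$ and the map $X$, and so $\alpha$ and $c$. Then $X(\beta')=-\nu$ determines $\beta'\in(L/2,L-\alpha)$.

\emph{Existence.} The image of the map in Lemma \ref{l.var} is open. It meets the connected set $\cD$, as one sees by taking $x=y$ small and $z=1/2$. So it suffices to show that the image is relatively closed in $\cD$.

The two factors mentioned before \eqref{sizes} equal $1+O(q^j)$. Hence $(M,N,r)=c(M_0,N_0,r_0)+O(c)$ and $\log a=\log a_0+O(w)$, where
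\[
M_0=\frac1B+\frac1{A+w},\quad N_0=\frac1A+\frac1{B+w},\quad r_0=\frac1A-\frac1{A+w},\quad a_0=\frac{AB}{(A+w)(B+w)}.
\]
Here $\sqrt{a_0M_0/N_0}=A/(A+w)$ and $\sqrt{a_0N_0/M_0}=B/(B+w)$. Substitution shows that $(a_0,M_0/N_0,r_0/N_0)$ lies on the critical surface $\mathcal C=\{(a,\kappa,s):a<\kappa<1/a,\ s=\gamma_\kappa\}$. Since $c/M\lesssim B$ for $B\le1$, we get
\begin{equation}\label{crit}
\operatorname{dist}\big((a,M/N,r/N),\mathcal C\big)\lesssim B+w
\end{equation}
as long as $(a,M/N)$ stays in a fixed compact subset of $(0,1)\times(0,\infty)$.

Now let $(a,M,N,r)$ range over the image points in a compact subset of $\cD$. By \eqref{crit}, $1-yz$ is bounded below. By \eqref{sizes}, $y(1-z)\asymp1-y$. So $y$, $1-y$ and $1-z$ are bounded below. Then \eqref{sizes} gives $c\asymp1$ and bounds $x$ and $z$ below. The preimages therefore stay in a compact set, as required.

The other claims follow from Lemmas \ref{l.var} and \ref{l.scale}(b).
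\end{proof}

\section{Asymptotic expansion of the $q$-binomial moments}\label{s.exp}

The aim of this section is to expand $\partial_t\log\cB_r$. In statements about the gas, $M,N,r$ are integers, $\Lambda$ is large, and
\begin{equation}\label{poly}
M+1/t\le\Lambda^{\varkappa}
\end{equation}
for a fixed $\varkappa$. By \eqref{sizes}, \eqref{sizes2} and Lemma \ref{l.scale}, we then have $e_4\le\Lambda^C$ and $t\lesssim\log\Lambda$. A quantity is \emph{negligible} if it is $O(\Lambda^{-D})$ for every $D$.

\subsection{Rigidity}
The \emph{cell} of a site $\ell$ is $[\ell,\ell+1]$. Let $\hat\mu_j$ be Lebesgue measure on the cells of type $j$, let $\hat\mu=\hat\mu_1+\hat\mu_2$, and put
\[
\phi(\xi)=2\int\log|\xi-\lambda|\,d(\hat\mu-\mu)(\lambda),\qquad\xi\in\mathbb C .
\]

\begin{lemma}\label{l.rigid}
Assume \eqref{poly}, fix $\e<\e_0$ and put $K=\log^2\Lambda$. Let $\cE$ be the event that $\sup|\phi|\le4K$ and that $\hat\mu_j-\mu_j$ vanishes outside $\cO_j^\e$ for $j=1,2$. Then $\mathbf E[(1+\sum_i\ell_i)\mathbf 1_{\cE^c}]$ is negligible.
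\end{lemma}

\begin{proof}
\emph{Step 1: local moves.} Moving the largest particle from a site $\ell>N$ to the smallest vacant site shows that
\[
\mathbf P(\max_i\ell_i=\ell)\le(N+1)(\ell+M)^{2M}e^{-t(\ell-N)}.
\]
So we may assume that all particles lie in $[0,\Lambda^C]$, with $\Lambda^C>e_4+1$. A permutation of the sites acts bijectively on configurations. Hence a fixed permutation multiplies the weight by more than $e^K$ with probability at most $e^{-K}$. By a union bound, we may assume that no permutation of at most three sites in $[0,\Lambda^C]$ does so. We show that $\cE$ then holds.

Let $\xi,\xi',\xi''$ be points in the cells concerned. By Stirling's formula and a comparison of sums with integrals, moving a particle of type $j$ from $\xi$ to a vacant cell at $\xi'$ raises the logarithm of the weight by
\begin{equation}\label{move1}
U_j(\xi)-U_j(\xi')+\phi(\xi')-\phi(\xi)+O(\log\Lambda).
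\end{equation}
Let $i\ne j$. Moving a particle of type $j$ from $\xi''$ to a vacant cell at $\xi'$, and one of type $i$ from $\xi$ to $\xi''$, raises it by
\begin{equation}\label{move2}
U_i(\xi)-U_j(\xi')+(U_j-U_i)(\xi'')+\phi(\xi')-\phi(\xi)+O(\log\Lambda).
\end{equation}
By assumption, both expressions are at most $K$.

\emph{Step 2: the maximum principle.} Let $S_j^+$ be the union of the cells of type $j$, with the saturated interval removed. Let $S_j^-$ be the part of $\operatorname{supp}\mu_j$ covered by vacant cells. Then $U_j\ge0$ on $S_j^+$ and $U_j\le0$ on $S_j^-$. So \eqref{move1} gives
\begin{equation}\label{osc}
\phi(\xi')-\phi(\xi)\le2K\qquad\text{for }\xi\in S_j^+,\ \xi'\in S_j^-.
\end{equation}
The function $\phi$ is continuous on the sphere and vanishes at infinity, and $\Delta\phi=4\pi(\hat\mu-\mu)$. It therefore attains its minimum on some $S_i^+$ and its maximum on some $S_j^-$.

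Suppose that $\max\phi-\min\phi>4K$. Then $i\ne j$ by \eqref{osc}. Since $U_j>U_i$ on $\operatorname{supp}\mu_i$, \eqref{move2} shows that no cell of type $j$ meets $\operatorname{supp}\mu_i$. As $\hat\mu_j$ and $\mu_j$ have the same mass,
\begin{equation}\label{mass}
(\hat\mu-\mu)(S_j^+)=\mu_j(\mathbb R)-\mu_j(\text{cells of type }j)\ge\mu(S_j^-).
\end{equation}
Take a smooth nondecreasing $\chi$ that equals $0$ below $\min\phi+2K$ and $1$ above $\max\phi-2K$. By \eqref{osc}, $\chi(\phi)=0$ on $S_i^-$ and $\chi(\phi)=1$ on $S_j^+$. Hence \eqref{mass} gives $\int\chi(\phi)\,d(\hat\mu-\mu)\ge0$. But this integral equals $-\frac1{4\pi}\int_{\mathbb C}\chi'(\phi)|\nabla\phi|^2$, which is negative because $\chi(\phi)$ is not constant. This contradiction proves $\sup|\phi|\le4K$.

\emph{Step 3: confinement.} Suppose that an interval $I\subset[e_2,e_3]$ is covered by occupied cells. Testing $\Delta\phi$ against a bump function on the disc with diameter $I$ gives $|I|\lesssim K$. On $[e_2,e_3]$ we have $|U_j'|\le\eta$. So for each $j$ there is a point $\xi'_j$ in a vacant cell with $U_j(\xi'_j)\lesssim K$. By \eqref{move1}, $U_j\lesssim K$ on all cells of type $j$.

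By \eqref{tanh} and Lemma \ref{l.scale}(c), $|U_j'|\gtrsim\Lambda/d$ at the positive points of $\cO_j^\e\setminus\cO_j^{\e/2}$. Proposition \ref{p.eq} now gives $U_j\gtrsim\Lambda$ at all unsaturated points outside $\cO_j^\e$, and $-U_1\gtrsim\Lambda$ at all saturated points outside $\cO^\e_1$. In particular, cells of type $j$ contain no unsaturated point outside $\cO_j^\e$.

If the saturated interval is not empty, then $r\ge e_1$. So some cell of type 1 contains a point $\xi$ with $U_1(\xi)\ge0$. By \eqref{move1}, no vacant cell contains a saturated point outside $\cO_1^\e$. By \eqref{move2} with $\xi'=\xi_2'$, and since $U_2(e_2)\gtrsim\Lambda$, no cell of type 2 meets $[0,e_2]$. Thus $\cE$ holds.
\end{proof}

\subsection{Loop equations}
We first solve the linearized equations. Let $2\e<\e_0$. For $f$ continuous on $\Gamma^\e$ and $\xi$ outside $\Gamma^\e$, put
\[
\cL f(\xi)=\frac1{\sigma(\xi)}\Big(\oint_{\Gamma^\e}\frac{\sigma(\lambda)f(\lambda)}{\xi-\lambda}\,d\lambda+[f]\Big).
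\]
The constant $[f]$ is chosen so that the integral of $\cL f$ around $\Gamma_1^{2\e}$ vanishes. It is the coefficient of $\xi^{-2}$ in $\cL f$ at infinity. Call a function \emph{normalized} if it is holomorphic on and outside $\Gamma^\e$, is $O(\xi^{-2})$ at infinity, and has zero integral around $\Gamma_1^\e$. Then $\cL f=f$ for normalized $f$, and $\cL f=0$ if $\sigma f$ is holomorphic on the closure of $\cO^\e$. For a function of $n$ variables let
\[
\|m\|_\e=\sup_{v_1,\dots,v_n\notin\cO^\e}|m(v_1,\dots,v_n)|\prod_ld(v_l).
\]

\begin{lemma}\label{l.lin}
We have $\|\cL f\|_{2\e}\lesssim\sup_{\Gamma^\e}d|f|$ and $|[f]|\lesssim\int_{\Gamma^\e}\tau|f|\,|d\lambda|$, where $\tau=\sqrt{(d+d_3)(d+d_4)}$.
\end{lemma}

\begin{proof}
Outside $\cO^\e$ we have $|\sigma|\asymp d\tau$. On $\Gamma_1^\e$ and $\Gamma_1^{2\e}$ we have $d\asymp\Lambda$ and $\tau\asymp c$, while $\tau\asymp\sqrt{d_4d}$ on $\Gamma_2^\e$. By convexity, the part of $\Gamma^\e$ where $d\le D$ has length $O(D)$. Also
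\begin{equation}\label{sep}
|\xi-\lambda|\asymp d(\xi)+d(\lambda)\qquad\text{for }\lambda\in\overline{\cO^\e},\ \xi\notin\cO^{2\e}.
\end{equation}
Collapsing the contour onto $J_1$ gives $|\oint_{\Gamma_1^{2\e}}d\xi/\sigma|\asymp1/c$. The bound on $[f]$ follows.

Let $\sup d|f|=1$ and fix $\xi_0\in\Gamma_1^{2\e}$. For $\xi\notin\cO^{2\e}$,
\[
|\sigma\cL f(\xi)-\sigma\cL f(\xi_0)|\lesssim\int_{\Gamma^\e}\frac{\tau(\lambda)\,d(\xi)\,|d\lambda|}{d(\lambda)(d(\lambda)+d(\xi))}\lesssim c+\sqrt{d_4d(\xi)}\lesssim\tau(\xi).
\]
The integral of $\cL f$ around $\Gamma_1^{2\e}$ vanishes, so this forces $|\sigma\cL f(\xi_0)|\lesssim c$. Hence $|\sigma\cL f|\lesssim\tau$.
\end{proof}

Put $\cK_i=\cK$ for even $i$ and $\cK_i=-1$ for odd $i$. Let
\[
\delta(v,\xi)=-\tfrac12\log\big(1-(v-\xi)^{-2}\big)=\sum_{h\ge1}\frac{(v-\xi)^{-2h}}{2h}.
\]
The loop equations will take the form
\begin{equation}\label{loop}
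m_{n+1}(\,\cdot\,,v)=\cL\Big[\xi\mapsto\sum_{i,I}\frac{\cK_{i+|I|}(\xi)}{i!}\,m_{i+n-|I|}(\xi,\dots,\xi,v_{I^c})\prod_{l\in I}\delta(v_l,\xi)\Big],\qquad m_0=1 .
\end{equation}
The sum is over $i\ge0$ and $I\subset\{1,\dots,n\}$, omitting $(0,\emptyset)$ and $(1,\emptyset)$. By \eqref{sep} and Lemmas \ref{l.scale}(c) and \ref{l.lin}, the term $(i,I)$ contributes at most
\begin{equation}\label{termsize}
C\Lambda^{1-i-|I|}\,\|m_{i+n-|I|}\|_\e
\end{equation}
to $\|m_{n+1}\|_{2\e}$. Each further power of $(v_l-\xi)^{-2}$ in $\delta$ gives another factor $\Lambda^{-2}$.

Give the $h$th term of $\delta$ the order $h$. Then \eqref{loop} has a formal solution $m_n=\sum_hm_n^{(h)}$ with $m_n^{(h)}=0$ for $n>2h$. It is constructed by upward induction on $h$ and, for each $h$, downward induction on $n$. The $m_n^{(h)}$ are defined for all $(x,y,z,c)$ and are continuous in these parameters. They are holomorphic off the bands, normalized in the first variable, and jointly homogeneous of degree $-2h$ in $(c,v)$. By induction,
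\begin{equation}\label{formal}
\|m_n^{(h)}\|_\e\lesssim\Lambda^{n-2h}.
\end{equation}
For $h\ge1$ let $-f_h$ be the coefficient of $\xi^{-2}$ in $m_1^{(h)}$ at infinity. It is homogeneous of degree $2-2h$.

\begin{proposition}\label{p.exp}
Assume \eqref{poly}. For every $D$ and every sufficiently large $h_0=h_0(D,\varkappa)$,
\[
\partial_t\log\cB_r=\sum_{h=0}^{h_0}f_h+O(\Lambda^{-D}).
\]
\end{proposition}

\begin{proof}
Let $\cE$ be the event of Lemma \ref{l.rigid} for a small parameter $\e_1$. Let $\hat G$ be the Stieltjes transform of $\hat\mu$, so that
\[
e^{\hat G(\xi)}=\prod_i\frac{\xi-\ell_i}{\xi-\ell_i-1}.
\]
Put $W=\hat G-G$ and $m_n(v)=\mathbf E[\prod_lW(v_l)\mid\cE]$. On $\cE$ the function $W$ is normalized for every $\e>\e_1$. Also $\|W\|_{2\e_1}\lesssim\log^2\Lambda$, by the gradient estimate for the harmonic function $\phi$.

Let $\e\ge2\e_1$ and $v_l\notin\cO^{2\e}$. For $\xi$ in the closure of $\cO_j^\e$ consider
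\begin{equation}\label{nek}
\mathbf E\Big[\xi e^{-\hat G(\xi)}\prod_l\big(W(v_l)-\delta(v_l,\xi)\big)+a_j(\xi+\nu)e^{\hat G(\xi)}\prod_l\big(W(v_l)+\delta(v_l,\xi)\big)\Bigm|\cE\Big].
\end{equation}
Its poles are simple and lie at integers $\ell\ge1$. The first term has a pole when $\ell$ is occupied and $\ell-1$ is vacant. The second has one in the opposite case. The particle involved has type $j$. Pair the two cases by exchanging these two sites. Moving the particle from $\ell-1$ to $\ell$ increases $W(v)$ by $2\delta(v,\ell)$, and multiplies the weight by
\[
a_j\,\frac{\ell+\nu}{\ell}\prod_{\text{other }\ell_i}\Big(\frac{\ell-\ell_i}{\ell-1-\ell_i}\Big)^2 .
\]
So the residues of a pair cancel. What remains comes from pairs with one member outside $\cE$, and can be evaluated on that member. The residues of $e^{\pm\hat G}$ have one sign and sum to $\pm N$. Hence the residues of \eqref{nek} are negligible.

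Divide \eqref{nek} by $Q_j$ and apply $\cL$. The result is negligible, since $|H_j|\ge1-a$ on $\cO_j^{\e_0}$ by \eqref{herg}. Now substitute $\xi e^{-G}/Q_j=(\cK+1)/2$ and $a_j(\xi+\nu)e^G/Q_j=(\cK-1)/2$, and expand $e^{\pm W(\xi)}$. The term $(0,\emptyset)$ is annihilated by $\cL$, and the term $(1,\emptyset)$ gives $-m_{n+1}$. Thus the $m_n$ satisfy \eqref{loop} up to a negligible error.

We claim that for all $n$ and $h_0$, provided $2^{h_0+1}\e_1<\e_0$,
\begin{equation}\label{claim}
\Big\|m_n-\sum_{h\le h_0}m_n^{(h)}\Big\|_{2^{h_0+1}\e_1}\lesssim\Lambda^{(n-h_0)/2}.
\end{equation}
For $h_0=0$ this follows from the bound on $W$. Assume it for $h_0$ and insert it into \eqref{loop}. The sum over $i$ can be truncated with an error smaller than any prescribed power of $\Lambda^{-1}$, because $|W(\xi)|\le\Lambda^{-1/2}$. By \eqref{termsize}, the error in the term $(i,I)$ is $O(\Lambda^{(n+2-i-3|I|-h_0)/2})$. This is $O(\Lambda^{(n-h_0)/2})$ since $i+3|I|\ge2$. A nonzero formal term of order $h>h_0$ has $2h\ge n+1$, so its size $O(\Lambda^{n+1-2h})$ obeys the same bound. This proves \eqref{claim} for $(n+1,h_0+1)$.

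Finally $\sum_i\ell_i=\int\lambda\,d\hat\mu-N/2$, so \eqref{Br} gives
\[
\partial_t\log\cB_r=f_0-\mathbf E\int\lambda\,d(\hat\mu-\mu).
\]
Up to a negligible error, the last expectation is the coefficient of $\xi^{-2}$ in $m_1$. Compute it on a circle of radius $\Lambda^C$, and apply \eqref{claim} with $h_0$ large.
\end{proof}

\subsection{The coefficients}
The first correction is computed in Appendix \ref{a.ell}.

\begin{proposition}\label{p.f1}
At fixed $M,N,r$ we have $f_1=-\partial_t\log\big((p;p)_\infty\,\Xi^{1/12}\big)$.
\end{proposition}

To integrate in $t$ we need bounds that remain useful as $t\to0$.

\begin{lemma}\label{l.coef}
For $h\ge1$,
\[
|f_h|\lesssim c\sqrt y\,\Lambda^{1-2h}\log\frac2{1-z}\lesssim c\,\mathsf L\,\Pi^{1-2h}.
\]
If $y$ is small enough, then also $|f_0-rr'\partial_t\log b|\lesssim cy\Lambda$.
\end{lemma}

\begin{proof}
The second inequality follows from \eqref{sizes2} and Lemma \ref{l.scale}(b), because $\sqrt y=e^{-B/2}$ absorbs all powers of $1+B$.

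We turn to the first. By \eqref{loop} and \eqref{formal}, $m_1^{(h)}=\cL f$ with $|f|\lesssim(1+|\cK|)\Lambda^{2-2h}/d^2$. So $\tau|f|\lesssim c\Lambda^{1-2h}/d$ on both contours. Since $d_4/d_3\asymp(1-z)^{-2}$, Lemma \ref{l.lin} gives the claimed bound without the factor $\sqrt y$. It remains to treat small $y$.

For $h\ge0$ put
\[
\mathsf A=\xi e^{-G}\sum_i\frac{(-1)^i}{i!}m_i^{(h)}(\xi,\dots,\xi),\qquad\mathsf B=(\xi+\nu)e^G\sum_i\frac1{i!}m_i^{(h)}(\xi,\dots,\xi).
\]
The function $\mathsf A+a_j\mathsf B$ is holomorphic near $J_j$. For $h=0$ this is Proposition \ref{p.eq}, and for $h\ge1$ it is \eqref{loop} with $n=0$. The coefficient of $\xi^{-1}$ in $\mathsf A+a\mathsf B$ at infinity is $(1-a)f_h$. Hence $(1-a)f_h=a(1-q)\oint_{\Gamma_1^\e}\mathsf B$, and therefore
\begin{equation}\label{fh}
f_h=\partial_t\log b\,\oint_{\Gamma_1^\e}(\mathsf A+\mathsf B)\,d\xi,\qquad\partial_t\log b=\frac{a(1-q)}{(1-a)(1-aq)}\lesssim\frac c\Lambda .
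\end{equation}

For small $y$ we have $r,\nu,e_2\lesssim\Lambda$ and $e_3\asymp\Lambda/y$. So an annulus $C\Lambda\le|\xi|\le\Lambda/(Cy)$ separates $\cO_1^\e$ from $\cO_2^\e$. Let $G_j$ be the Stieltjes transform of $\mu_j$. From $Q_2(e_3)=0$ we get $G(e_3)\ge-\nu/e_3$. So $|G_2(e_3)|=G_1(e_3)-G(e_3)\lesssim y$, and $G_2=O(y)$ on the annulus.

For $h=0$, integrate over $|\xi|=C\Lambda$ and replace $G$ by $G_1$. This costs $O(y\Lambda^2)$, and the new integral equals $r^2+\nu r=rr'$.

For $h\ge1$, integrate over $|\xi|=\Lambda/\sqrt y$. There both $\xi e^{-G}$ and $(\xi+\nu)e^G$ equal $\xi+O(\Lambda)$. The Laurent series of $\xi\mapsto\xi\,m_i^{(h)}(\xi,v)$ in the annulus has no constant term. So on this circle \eqref{formal} improves by a factor $\sqrt y$, and $|m_i^{(h)}(\xi,\dots,\xi)|\lesssim y^{(i+1)/2}\Lambda^{-2h}$. The leading terms of $\mathsf A$ and $\mathsf B$ cancel for $i=1$. Thus the integral in \eqref{fh} is $O(\sqrt y\,\Lambda^{2-2h})$, as required.
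\end{proof}

\section{Proof of the main results}\label{s.main}

We now integrate Proposition \ref{p.exp} in $t$ at fixed $M,N,r$. Since $\gamma_\kappa$ is nonincreasing in $a$, decreasing $t$ keeps us in $\cD$. By \eqref{sizes}, $r'/M\lesssim(1-z)/(1-y)$, and so
\begin{equation}\label{ysmall}
y\lesssim tM/r'\qquad\text{for }t\le1 .
\end{equation}
Let $\mathsf h(n)=\prod_{j<n}j!$. MacMahon's number of boxed plane partitions is
\[
\mathcal M=\frac{\mathsf h(k)\,\mathsf h(r)\,\mathsf h(r')\,\mathsf h(k+r+r')}{\mathsf h(M)\,\mathsf h(N)\,\mathsf h(r+r')}.
\]

\begin{lemma}\label{l.zero}
As $t\to0$ with $M,N,r$ fixed,
\[
b^{-rr'}\cB_r\to\mathcal M\qquad\text{and}\qquad b^{-rr'}\,\mathsf S\,\frac{e^{\zeta'(-1)}}{(p;p)_\infty}\,\Xi^{-1/12}e^{-\cI}\to\mathcal M .
\]
\end{lemma}

\begin{proof}
The weight \eqref{weight} is a polynomial times an exponential. Rescale the particles of type 2 by $t$. To leading order the sum factors into a Meixner sum and a Laguerre integral:
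\[
Z_{r,k}\sim\frac{q^{\binom r2}}{(1-q)^{rr'}}\prod_{j<r}j!\,(j+\nu)!\ \cdot\ t^{-k(k+r+r')}\prod_{j<k}j!\,(j+r+r')!.
\]
The first limit follows from \eqref{Br}, since $MN=rr'+k(k+r+r')$ and $b\sim t/(1-q)$.

By \eqref{ysmall}, $x,y\to0$, so the first terms dominate in \eqref{sys} and \eqref{kseries}. With $c'=(1-q)c$,
\[
r\sim c'x(1-z),\qquad r'\sim c'y(1-z),\qquad k\sim c'z(x+y),\qquad b\sim(1-z)(x+y).
\]
In particular $z\to k/(k+r+r')$ and $x/y\to r/r'$. The values of $\Theta$ at $x,qx,y,qy$ tend to $1$, while $\Theta(\omega)\to1-\omega$ locally uniformly. Also
\[
\log\frac{\Theta(x\omega)}{\Theta(qx\omega)}=(1-q)\Big(\frac{yz}\omega-x\omega\Big)+O(y^2),
\]
so there is a critical point with $\omega^2\sim-yz/x$. Substituting into \eqref{defI} and \eqref{defXi} gives
\[
-\cI-rr'\log b\to\tfrac12\sum\pm\,n^2\log n,\qquad\Xi\to\prod n^{\pm1}.
\]
Here $n$ runs over the seven arguments in $\mathcal M$, with the plus sign for the numerator. Since $\sum\pm n=\sum\pm n^2=0$, the second limit follows from the definition of $\mathsf S$.
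\end{proof}

\begin{proof}[Proof of Theorem \ref{t.unif}]
For $h\ge2$ let $F_h=\int_0^tf_h\,dt'$. Since $\partial_t\Pi=-c$, Lemma \ref{l.coef} gives $|F_h|\lesssim\mathsf L\,\Pi^{2-2h}$.

\emph{Step 1: integration.} Fix a large $D$. Define $t_0<t_1<t$ by $b(t_0)=\cN^{-D}$ and $b(t_1)=2\cN^{-D}$. On $[t_0,t]$ we have $\Pi\ge\cN^\e$ by monotonicity, and $B\lesssim\log\cN$ by \eqref{sizes2}. So $\Lambda\ge\cN^{\e/2}$, and \eqref{poly} holds on the whole interval with a fixed $\varkappa$. Take $h_0>n$ large, and put
\[
\Psi(t')=\log(b^{-rr'}\cB_r),\qquad\tilde\Psi(t')=\log\mathcal M+\int_0^{t'}\Big(\sum_{h=0}^{h_0}f_h-rr'\partial_t\log b\Big).
\]
By Proposition \ref{p.exp}, $\Psi-\tilde\Psi$ varies by $O(\cN^{-D})$ on $[t_0,t]$. For $t'\le t_1$, \eqref{ysmall} shows that $y$ is small, and then $\Lambda\asymp r'\ge1$, $cy\asymp M$ and $y\gtrsim t'$. By Lemma \ref{l.coef} the integrand is $O(M^2/\sqrt{t'})$ there. Hence
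\begin{equation}\label{anch}
\tilde\Psi(t_0)=\log\mathcal M+O(\cN^{2-D/2}),\qquad\Psi(t_1)-\Psi(t_0)=O(\cN^{2-D/2}).
\end{equation}

\emph{Step 2: the constant of integration.} Write $\cB_r$ as a sum over path configurations in the $M\times N$ rectangle, and replace the turning weights $1-b$ and $1-qb$ by $1$. This shows that
\[
b^{-rr'}\cB_r=\mathsf P(b)\big(1+O(bMN)\big),
\]
where $\mathsf P$ is a Laurent polynomial with nonnegative coefficients. By Lemma \ref{l.zero}, $\mathsf P$ is a polynomial with $\mathsf P(0)=\mathcal M$. It is nondecreasing and convex on $[0,\infty)$, so
\[
2\mathsf P(b)-\mathsf P(2b)\le\mathcal M\le\mathsf P(b).
\]
Taking $b=\cN^{-D}$ and using \eqref{anch}, we get $\Psi(t_0)=\log\mathcal M+O(\cN^{2-D/2})$. Therefore $\Psi(t)=\tilde\Psi(t)+O(\cN^{2-D/2})$.

Lemma \ref{l.var}, Proposition \ref{p.f1} and Lemma \ref{l.zero} evaluate the terms $h=0,1$ of $\tilde\Psi(t)$. The terms $h>n$ are $O(\mathsf L\,\Pi^{-2n})$. So is $\cN^{2-D/2}$ for large $D$, because $\Pi\lesssim\cN\log\cN$. Thus $\cB_r$ is given by \eqref{e.unif}.

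\emph{Step 3: from moments to probabilities.} For $j\ge r$ we have $1\le\binom jr_q\le1/(q;q)_\infty$. Hence
\[
\Pr(\h_{M,N}=r)\le\Pr(\h_{M,N}\ge r)\le\cB_r\le\Pr(\h_{M,N}=r)+\cB_{r+1}/(q;q)_\infty .
\]
In $Z_{r+1,k-1}$, change the type of the largest particle of type 1. By \eqref{Br} this gives $\cB_{r+1}/\cB_r=\mathbf E\sum q^{\ell-r}$, where the sum is over the particles $\ell$ to the right of all particles of type 1. The sum is at most $1/(1-q)$. On the event $\cE$ of Lemma \ref{l.rigid}, each of its terms has $\ell-r\ge\ell-e_2\gtrsim\Lambda$. So $\cB_{r+1}/\cB_r$ is negligible, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Theorem \ref{t.rate} and compactness, $\Pi\asymp N$ and $\mathsf L\asymp1$. All seven arguments in $\mathsf S$ are of order $N$. Apply Theorem \ref{t.unif}, use homogeneity, and expand $\mathsf S$. The last assertion follows from \eqref{DLM} and the continuity of $\cI$.
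\end{proof}

\begin{proof}[Proof of Corollary \ref{c.range}]
Here constants may depend on $a$ and on the compact set. The function $\gamma_\kappa$ is locally Lipschitz in $(a,\kappa)$. So \eqref{crit} and Lemma \ref{l.var} give $\partial_r\Pi\gtrsim r/N-\gamma_\kappa$. As $\Pi>0$, integration gives $\Pi\gtrsim(r-\gamma_\kappa N)^2/N\ge N^{2\e}$.

If $\kappa$ stays away from $[a,1/a]$, then \eqref{crit} gives $B+w\gtrsim1$. As in the proof of Theorem \ref{t.rate}, $1-y$ and $1-z$ are then bounded below. So $\Pi\gtrsim\Lambda\asymp M$ by \eqref{sizes2}. In both cases Theorem \ref{t.unif} applies.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l.scale}}\label{a.scale}

Since $p\le q$, the product formula gives, for $0\le u\le L$,
\begin{equation}\label{thetasize}
\theta(u)\asymp e^{u/2}(1-e^{-u})(1-e^{u-L}),\qquad|\theta(u+\ii\pi)|\asymp e^{u/2}.
\end{equation}
Let $\beta_0=\min(\beta,L-\beta)$, so that $e^{\alpha-\beta_0}=\max(x,qy)\asymp y$. Note also that $L/2-\alpha\ge\eta/2$.

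\begin{proof}[Proof of (a)]
Inserting \eqref{thetasize} into \eqref{XX}, we get
\begin{equation}\label{lengths}
\begin{gathered}
e_2-e_1\asymp|X''(L/2+\ii\pi)|\asymp c(1-z)\sqrt{xy},\qquad e_3-e_2\asymp c(1-z),\\
e_4-e_3\asymp c\sqrt z/(1-z),\qquad|X''(\ii\pi)|\asymp c(1-z)\sqrt z .
\end{gathered}
\end{equation}
In the same way,
\[
e_2=X(L/2+\ii\pi)-X(\beta_0)\asymp\frac{c(1-z)e^\alpha}{\theta(\beta_0-\alpha)\theta(\beta_0+\alpha)}\gtrsim\Lambda .
\]
If $\beta\ge L/2$, then $\beta_0-\alpha\ge\eta$, and so $e_2\asymp\Lambda$. If $\beta<L/2$, then $r\ge e_1$. In either case $e_2-r\lesssim\Lambda$. Finally $r=\mu([0,e_2])<e_2$.
\end{proof}

\begin{proof}[Proof of (b)]
By \eqref{fourier}, for real $v$,
\begin{equation}\label{gsize}
g(v+\ii\pi)=-\int_\beta^{\beta'}P(v-v'+\ii\pi)\,dv'\asymp e^{-\operatorname{dist}(v,\beta+L\mathbb Z)}.
\end{equation}
The integral of $g$ over a horizontal period of this line is $\eta$. Integrating \eqref{Xg} gives
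\begin{equation}\label{Piint}
\int_{-L/2}^{L/2}\big(X(v+\ii\pi)-r\big)g(v+\ii\pi)\,dv=r'L-(M+N)\alpha-\nu\beta'-r\eta=\Pi .
\end{equation}
By \eqref{XX}, $0\le X(v+\ii\pi)-e_2\lesssim c(1-z)\min(1,e^{\alpha-|v|})$. By \eqref{gsize}, $g(v+\ii\pi)\lesssim e^{-||v|-\beta_0|}$. With (a), this gives $\Pi\lesssim(1+\beta_0-\alpha)\Lambda\lesssim(1+B)\Lambda$. For the lower bound, restrict the integral to $[-\alpha-\eta/4,-\alpha]$. There $X-e_2\asymp c(1-z)$ and $g\gtrsim y$.
\end{proof}

\begin{proof}[Proof of (c)]
The separation follows from (a). Let $u$ tend to a half-period $u_0$ over $e\in\{e_2,e_3\}$ in \eqref{RQ}. With $J_j$ the band containing $e$, this gives
\[
H_j(e)=\frac{2\sqrt{2a_je(e+\nu)}\;g(u_0)}{\sqrt{|J_j|\,|X''(u_0)|}}.
\]
By \eqref{gsize}, $g(L/2+\ii\pi)\asymp\sqrt{x/y}$ and $g(\ii\pi)\asymp y\sqrt z$. So \eqref{lengths} yields
\[
H_1(e_2)\asymp\sqrt{ae_2(e_2+\nu)}\,/\Lambda,\qquad H_2(e_3)\asymp\sqrt{ae_3(e_3+\nu)}\;y/c .
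\]
We shall use the identity $\cK^2=1+4a_j\xi(\xi+\nu)/Q_j^2$.

On $\cO_1^{\e_0}\setminus\cO_1^\e$, \eqref{herg} gives $\Re H_1\asymp H_1(e_2)$. Also $|\sigma_1|\asymp\Lambda$ and $|\xi(\xi+\nu)|\lesssim e_2(e_2+\nu)$ there. Hence $|\cK|\lesssim1$.

For the second band, \eqref{YY} and \eqref{thetasize} give
\[
\sqrt{\frac{e_3}{a(e_3+\nu)}}=Y(\ii\pi)\asymp\frac{1-yz}{1-x}\ge1-yz .
\]
With \eqref{sizes2}, it follows that $(1-a)e_3\gtrsim d_3H_2(e_3)$. If $\e_0$ is small, then $\Re\frac1{\xi-\lambda}\asymp1/d(\xi)$ for $\xi\in\cO_2^{\e_0}$ and $\lambda\in J_1$. So \eqref{herg} gives
\[
|H_2(\xi)|\gtrsim H_2(e_3)\,\frac{d_3}{d}\Big(1+\frac d{e_3}\Big).
\]
On $\cO_2^{\e_0}\setminus\cO_2^\e$ we also have $|\sigma_2|\asymp\sqrt{d_4d}$ and $|\xi(\xi+\nu)|\le e_3(e_3+\nu)(1+d/e_3)^2$. Therefore
\[
\frac{|Q_2|}{\sqrt{a|\xi(\xi+\nu)|}}\gtrsim y\sqrt{\frac{d_3}d}\asymp\frac\Lambda{\sqrt{d_3d}},
\]
which is the claim.
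\end{proof}

\section{Elliptic function calculations}\label{a.ell}

In this appendix $G=\log Y$ is a function of $u$. A dot denotes the derivative at fixed $u$ along a variation of $(x,y,z,c)$ with $\dot M=\dot N=0$. The basic identity is
\begin{equation}\label{basic}
\dot GX'-\dot Xg=\dot k-c\,\dot t\,P(u+\alpha).
\end{equation}
Indeed, the left side is elliptic, and it equals $X'$ times the variation of $G$ at fixed $X$. Its residues at $\beta$ and $\beta'$ vanish, because $X(\beta)=0$ and $X(\beta')=-\nu$ do not vary. Near $\alpha$ we have $G=N/X+O(X^{-2})$, and near $-\alpha$ we have $G=t-M/X+O(X^{-2})$. So the two sides have the same principal parts. The left side also equals $(X\dot G)'-(Xg)^{\textstyle\cdot}$, so its mean is $\dot k$ by \eqref{kseries}. This proves \eqref{basic}.

The function $V=\dot X/X'$ is odd and $2\pi\ii$-periodic, and $V(u+L)=V(u)-\dot L$. Its only possible poles are simple poles at the four half-periods $u_1,\dots,u_4$.

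\begin{proof}[Proof of Lemma \ref{l.var}]
Suppose that $\dot k=\dot t=0$ as well. Then $V=\dot G/g$. Since $g$ does not vanish at the half-periods, $V$ is entire. So $V'$ is constant, and periodicity and oddness give $V=0$. Thus $\dot L=0$ and $\dot X=\dot G=0$, and the variation is trivial. This proves invertibility.

For real $u$ let
\[
S(u)=N\log|\theta(u-\alpha)|-M\log|\theta(u+\alpha)|+\nu\log|\theta(u-\beta')|+r'u,
\]
which is a primitive of $Xg$. By \eqref{basic}, the variation of $S$ at fixed $G$ is
\begin{equation}\label{Svar}
\dot S-X\dot G=-\dot k\,u-c\,\dot t\,\psi(u+\alpha)+\text{const}.
\end{equation}
The left side extends meromorphically in $u$, so the constant is the same on the whole line. We have $S(u+L)-S(u)=\Pi+r\eta$, as in \eqref{Piint}. Hence $\dot\Pi+\dot r\eta=-\dot kL-c\dot t$. Since $\dot k=-\dot r$, this gives both derivatives of $\Pi$.

Let $S_+$, $S_-$, $S_\infty$ be the limits of $S-N\log|G|$ at $\alpha$, of $S+M\log|G-t|$ at $-\alpha$, and of $S+\nu\log|Y|$ at $\beta'$. Put $T=NS_+-MS_-+\nu S_\infty$. By \eqref{values},
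\begin{align*}
T={}&-N^2\log\frac Nc-M^2\log\frac Mc-2MN\log\theta(w)+2N\nu\log\theta(A+\eta)-2M\nu\log\theta(\alpha+\beta')\\
&+\nu^2\log\frac{\theta(\eta)\theta(A+\eta)}{\theta(A)}+r'\big((M+N)\alpha+\nu\beta'\big).
\end{align*}
Rewrite this in terms of $\Theta$. We have $\Theta(qxz)=\Theta(y)$, and the relation $Y(-\alpha)=1/a$ reads $a=\Theta(x)\Theta(y)/(\Theta(qx)\Theta(qy))$. Comparing with \eqref{defI}, we find
\begin{equation}\label{IT}
-2\cI=T-r'\Pi-r'\nu\eta+(N^2-\nu^2)t+2MN\log(1-a).
\end{equation}
Now evaluate \eqref{Svar} at the three points. At $-\alpha$ we hold $G-t$ fixed, which adds $\dot tX$ and cancels the pole. The constant drops out because $N-M+\nu=0$, and we get
\[
\dot T=-\dot k\big((M+N)\alpha+\nu\beta'\big)-\dot t\,\big(c(M+N)\psi(w)+Mc_0+c\nu\psi(\alpha+\beta')\big).
\]
On the other hand, by \eqref{Xg},
\[
2\int\lambda\,d\mu=\operatorname*{Res}_{u=\alpha}X^2g=Nc_0+c(M+N)\psi(w)+c\nu\psi(A+\eta)-cr'.
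\]
Using $X(\beta')=-\nu$ and \eqref{Piint}, we arrive at
\[
\dot T=\dot r\,(r'L-\Pi-r\eta)-\dot t\Big(2\int\lambda\,d\mu+cr'-\nu^2\Big).
\]
Differentiating \eqref{IT} now gives $\dot\cI=\Pi\dot r-f_0\dot t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.f1}]
Take $\dot k=0$ and $\dot t=1$. Both sides of the claim are continuous in $(x,y,z,c)$, so we may assume $\beta\ne L/2$. Write $P=\wp+P_0$, where $\wp$ is the Weierstrass function. Put $\mathsf d=p^{1/24}(p;p)_\infty$. From \eqref{fourier} and the heat equation $\partial_L(\mathsf d^3\theta)=-\frac12\mathsf d^3\theta''$,
\begin{equation}\label{heat}
P_0=2\partial_L\log\mathsf d,\qquad P(\eta)-\psi(\eta)^2-3P_0=2\partial_L\log\theta(\eta).
\end{equation}

\emph{Step 1: a residue formula.} At order one, \eqref{loop} reads
\[
m_2^{(1)}(\,\cdot\,,v)=\cL\big[-\tfrac12(v-\xi)^{-2}\big],\qquad m_1^{(1)}=\cL\big[\tfrac12\cK(\xi)\,m_2^{(1)}(\xi,\xi)\big].
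\]
The function $\sigma(X(u))$ is a constant multiple of $X'(u)$. So $X'\cL f$ is the unique holomorphic function on the cylinder, with mean zero, such that $X'(\cL f-f)$ extends holomorphically across each boundary circle and is invariant under $u\mapsto u^*$. By \eqref{XX},
\[
\frac{X'(u)X'(v)}{(X(u)-X(v))^2}=P(u-v)-P(u+v).
\]
It follows that $X'(u)X'(v)\,m_2^{(1)}(X(u),X(v))=P(u+v)$.

Next, $\chi(u)=\cK P(2u)/(2X'(u))$ is invariant under $u\mapsto u^*$. Near the boundary circles its only poles are the $u_i$, since $H_j\ne0$ on $J_j$. So $X'm_1^{(1)}$ is the even elliptic function with the same principal parts and mean zero. As $X'\sim X^2/c$ at $\alpha$,
\[
f_1=-c\sum_i\operatorname*{Res}_{u=u_i}\psi(\alpha-u)\chi(u).
\]
Let $P_i,P_i',\dots$ be the values of $P,P',\dots$ at $\alpha-u_i$, and let $g_i,g_i''$ be those of $g,g''$ at $u_i$. With $u=u_i+\epsilon$, we have
\[
\cK=-\coth\big(g_i\epsilon+\tfrac16g_i''\epsilon^3+\cdots\big),\quad X'=-2c\big(P_i'\epsilon+\tfrac16P_i'''\epsilon^3+\cdots\big),\quad P(2u)=\frac1{4\epsilon^2}+P_0+\cdots.
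\]
The odd part of $\psi(\alpha-u)$ in $\epsilon$ is $P_i\epsilon+\frac16P_i''\epsilon^3+\cdots$. Put $\varrho_i=-P_i/(2g_iP_i')$. Then
\begin{equation}\label{f1a}
f_1=\frac1{48}\sum_i\varrho_i\Big(\frac{P_i''}{P_i}-\frac{P_i'''}{P_i'}-\frac{g_i''}{g_i}+2g_i^2+24P_0\Big).
\end{equation}

\emph{Step 2: variational formulas.} By \eqref{basic},
\[
\dot G=Vg+\frac12-\frac{\varrho_ig_i}\epsilon\Big(1+\Big(\frac{P_i''}{2P_i}-\frac{P_i'''}{6P_i'}\Big)\epsilon^2+\cdots\Big).
\]
Since $\dot G$ is regular at $u_i$, the symmetries of $V$ give $V=\varrho_i/\epsilon-\dot u_i+V_i\epsilon+\cdots$ for some $V_i$. Therefore
\[
V'=-\sum_i\varrho_iP(u-u_i),\qquad\sum_i\varrho_i=-\dot L,\qquad\sum_iV_i=-4P_0\sum_i\varrho_i .
\]
The last identity holds because the values of $\wp$ at the three nonzero half-periods sum to zero. Comparing the coefficients of $\epsilon$ in $\dot G$ gives
\[
\partial_t\log|g_i|=V_i+\frac{\varrho_i}2\Big(\frac{g_i''}{g_i}-\frac{P_i''}{P_i}+\frac{P_i'''}{3P_i'}\Big).
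\]
Combine this with \eqref{f1a} and $P'''=12(P-P_0)P'$. We obtain
\begin{equation}\label{f1b}
f_1+\frac1{24}\partial_t\log\prod_i|g_i|=\sum_i\varrho_i\Big(\frac{P_0}2-\frac{P_i}6+\frac{g_i^2}{24}\Big).
\end{equation}

\emph{Step 3: integration.} By \eqref{heat}, $\frac12P_0\sum\varrho_i=-\partial_t\log\mathsf d$. Since $X=c/(\alpha-u)+O(1)$ near $\alpha$, we have $\sum\varrho_iP_i=-V'(\alpha)=\partial_t\log c$. Comparing Laurent expansions and using \eqref{heat},
\[
g^2=P(u-\beta)+P(u-\beta')+2\psi(\eta)\,g+2\partial_L\log\theta(\eta).
\]
Because $X(\beta)$ does not vary, $V(\beta)=-\dot\beta$ and $V'(\beta)=\partial_t\log|X'(\beta)|$. The same holds at $\beta'$. In particular $\sum\varrho_ig_i=V(\beta')-V(\beta)=0$, and so
\[
\sum_i\varrho_ig_i^2=-\partial_t\log\big|\theta(\eta)^2X'(\beta)X'(\beta')\big| .
\]
Thus \eqref{f1b} becomes
\[
f_1=-\partial_t\log\mathsf d-\frac1{24}\partial_t\log\Big|c^4\,\theta(\eta)^2X'(\beta)X'(\beta')\prod_ig_i\Big| .
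\]
The elliptic functions $g$ and $X'$ have disjoint divisors. Weil reciprocity therefore gives
\[
\frac{\prod_ig_i}{g(\alpha)^2g(-\alpha)^2}=\frac{X'(u_+)X'(u_-)}{X'(\beta)X'(\beta')}.
\]
By \eqref{values} and \eqref{Xi2}, the absolute value in the formula for $f_1$ equals $M^2N^2\,\Xi^2/p$. This proves the proposition.
\end{proof}

\end{document}
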